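\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{definition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rmk}[equation]{Remark}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{subsection}

\title[Trinomials and presentations]{Trinomials, finite fields, and
presentations of the groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite simple group of Lie type, other than a Ree group
${}^2G_2(q)$, has a presentation on two generators in which the total number
of letters and exponents is bounded by an absolute constant. This answers a
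question of Guralnick, Kantor, Kassabov, and Lubotzky. The main step is to
show that the addition in a finite field is determined by its multiplicative
group together with a bounded number of relations $a+b=1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

The classical presentations of a group of Lie type of rank $n$ over $\FF_q$
have a generator for each root and each element of the field. Much smaller
presentations exist. Babai, Goodman, Kantor, Luks, and P\'alfy \cite{BGKLP}
found presentations of length $O(\log^2\abs{G})$ for all types except the
twisted groups of rank one. The Suzuki groups are covered by \cite{Suzuki},
and the groups $PSU_3(q)$ were treated by Hulpke and Seress \cite{HS}.
Guralnick, Kantor, Kassabov, and Lubotzky \cite{GKKL1} then proved that,
leaving aside the Ree groups ${}^2G_2(q)$, the number of generators and
relations may be bounded independently of both $n$ and $q$.

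In \cite{GKKL2} the same authors reduced these bounds to $2$ generators and
$80$ relations. With $14$ generators they also obtained bit-length
$O(\log n+\log q)$, where exponents are written in binary. They introduced a
further measure of a presentation, its \emph{expo-length}, which counts the
exponents that occur and ignores their size. For the alternating groups they
found presentations of bounded expo-length. For the groups of Lie type the
field stands in the way. A field $\FF_{p^e}$ enters their relations through
minimal polynomials over $\FF_p$, and each nonzero coefficient costs an
exponent. They leave open \cite[\S 1]{GKKL2} whether two generators can be
chosen so that the number of exponents stays bounded as $e$ grows. They also
note that they cannot combine two generators with logarithmic bit-length.

\subsection{Presentations of bounded weight}

An \emph{expression} is formed from generators by taking products and integer
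powers. Its \emph{weight} is the number of letters and exponents in it. Thus
$(ab^{-7})^{1000}a$ has weight $5$. The weight of a presentation is the number
of generators plus the sum of the weights of the relators. A bound on the
weight bounds both the number of relations and the expo-length.

\begin{thm}\label{thm:main}
There is a constant $C$ with the following property. Every finite simple group
of Lie type of rank $n$ over $\FF_q$, other than ${}^2G_2(q)$, has a
presentation on two generators of weight at most $C$, all of whose exponents
have absolute value at most $(nq)^C$.
\end{thm}

In particular these presentations have bit-length $O(\log n+\log q)$.
Combining the theorem with \cite[Theorem~C]{GKKL2} and the classification, we
see that all finite simple groups apart from the groups ${}^2G_2(q)$ have
presentations of bounded expo-length. We prove nothing about the groups
${}^2G_2(q)$, which are also excluded in \cite{GKKL1} and \cite{GKKL2}. We
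have not computed $C$, and we do not improve on the count of $80$ relations.

\subsection{The field}

The direct approach would be to find, in every degree, an irreducible
polynomial over $\FF_p$ with a bounded number of terms. No such polynomials
are known in general. We use several reducible polynomials instead.

\begin{thm*}[Theorem~\ref{thm:field}]
There is a constant $r$ such that, for every finite field $F$ of
characteristic $p$, the kernel of $\FF_p[F^\times]\to F$ is generated as an
ideal by at most $r$ elements $[a]+[1-a]-[1]$.
\end{thm*}

Equivalently, the minimal polynomial of a primitive element of $\FF_q$ is the
greatest common divisor of $X^{q-1}-1$ and at most $r$ trinomials
$X^i+X^j-1$. The trinomials are chosen at random. The point is that a power
map $x\mapsto x^k$ is very rarely additive, unless it is close to a field
automorphism or takes few values.

\subsection{From the field to the group}

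Theorem~\ref{thm:field} gives a presentation of a root group as a module over
a torus. Three further steps lead to Theorem~\ref{thm:main}.
\begin{enumerate}
\item Boundedly many commutator relations force all the others in a Borel
subgroup.
\item The action on the building expresses a group of bounded rank in terms of
its Borel subgroup and its rank one subgroups.
\item A classical group of large rank is assembled from subgroups of bounded
rank and alternating groups, and the resulting generators are packed into two.
\end{enumerate}

\begin{rmk}
Several parts of the argument are related to earlier work.
\begin{itemize}
\item The closest result to Theorem~\ref{thm:field} that we know is due to
Grigorescu, Kaufman, and Sudan \cite{GKS}. They show that a BCH code of
Mersenne prime length and bounded designed distance is spanned by the cyclic
shifts of one word of bounded weight. This gives a version of the theorem,
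with one sparse polynomial, for the fields $\FF_{2^e}$ with $2^e-1$ prime.
\item The proof of Proposition~\ref{prop:rigid} adapts the sum-product method
of Bourgain, Katz, and Tao \cite{BKT}. Its use for multiplicative groups goes
back to Bourgain, Glibichuk, and Konyagin \cite{BGK}.
\item Lemma~\ref{lem:propagate} is a variant of an argument of Baumslag
\cite{Baumslag}, developed by Bieri and Strebel \cite{BS} and applied to Borel
subgroups in \cite{GKKL1}.
\item The passage to higher rank by means of tori, alternating groups, and the
Curtis--Tits theorem follows the plan of \cite{GKKL1} and \cite{GKKL2}. The
commutator device of Section~\ref{sec:two} comes from B.~H. and H.~Neumann
\cite{NN}.
\end{itemize}
\end{rmk}

\subsection{Organization of the paper}

Section~\ref{sec:weight} collects the operations that preserve a bound on the
weight. Section~\ref{sec:field} proves Theorem~\ref{thm:field}, and is
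independent of the rest of the paper. Section~\ref{sec:bounded} proves
Theorem~\ref{thm:main} in bounded rank, and Section~\ref{sec:large} proves it
for the classical groups of large rank.

\section{Bounded weight}\label{sec:weight}

Throughout, \emph{bounded} means bounded by an absolute constant, except in
Section~\ref{sec:bounded}, where the constant may depend on the rank. We write
$x^g=g^{-1}xg$ and $[x,y]=x^{-1}y^{-1}xy$.

\subsection{Short elements}

An element of a group is \emph{short} in a given set of generators if it is
the value of an expression of bounded weight. If $x$ and $g$ are short then
so is
\begin{equation}\label{eq:horner}
x\,x^g\cdots x^{g^{k-1}}=(xg^{-1})^kg^k
\end{equation}
for every $k$. This is Horner's rule, as used in \cite{GKKL2}.

\begin{lem}\label{lem:change}
Suppose that $G$ has a presentation of bounded weight on a set $Y$. Let $Y'$
be a subset of $G$ of bounded size. If the elements of $Y'$ are short in $Y$,
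and those of $Y$ are short in $Y'$, then $G$ has a presentation of bounded
weight on $Y'$.
\end{lem}

\begin{proof}
Adjoin $Y'$ with its defining relations, add the relations expressing $Y$ in
terms of $Y'$, and eliminate $Y$. Substitution at worst multiplies weights,
and it does not change the size of any exponent.
\end{proof}

\begin{rmk}\label{rmk:exponents}
In a presentation of bounded weight of a finite group $H$, we may take all
exponents to be at most $\abs{H}$ in absolute value. For each subexpression
$u^k$, working from the inside out, add the relator $u^{\abs{H}}$ and reduce
$k$ modulo $\abs{H}$. Exponents in expressions for elements of $H$ may of
course be reduced as well.
\end{rmk}

\subsection{Tight groups}

A finite group is \emph{tight} if it has a presentation of bounded weight in
which every element is short. Groups of bounded order are tight, and so are
abelian groups with a bounded number of generators. We shall often form the
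free product of boundedly many tight groups, and impose boundedly many
relations, each involving boundedly many elements of the factors. The result
has a presentation of bounded weight, whichever elements are involved.

\begin{lem}\label{lem:closure}
The following groups are tight:
\begin{enumerate}
\item an extension of a tight group by a tight group,
\item a subgroup of bounded index in a tight group,
\item the quotient of a tight group by the normal closure of boundedly many
elements.
\end{enumerate}
\end{lem}

\begin{proof}
Part (3) is clear. For (1), take the generators and relations of the kernel,
together with lifts of the generators of the quotient. Equate with elements of
the kernel the conjugates of its generators by these lifts, and the lifted
relators of the quotient.

For (2), let the index be $d$, and use the Reidemeister--Schreier
presentation. Write $\overline{w}$ for the coset representative of a word $w$.
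It suffices to show that if $w$ has bounded weight and $t$ is a
representative, then $tw\,(\overline{tw})^{-1}$ is freely equal to an
expression of bounded weight in the Schreier generators. We use induction on
the weight. Products present no difficulty. For a power, write
$w^k=(w^{d!})^{k'}w^{k''}$ with $0\le k''<d!$. The element $tw^{d!}t^{-1}$
lies in the subgroup and is short by the case of products. We raise it to the
power $k'$, and apply the case of products again to $w^{k''}$.
\end{proof}

\subsection{Generation in bounded rank}

We shall use two known results. The first is due to Guralnick and Kantor
\cite{GK}: every nontrivial element of a finite simple group belongs to a
generating pair. It follows that the same is true of every noncentral element
of a finite quasisimple group. The second is a consequence of the product
theorem.

\begin{thm}[Breuillard--Green--Tao \cite{BGT}, Pyber--Szab\'o \cite{PS}]
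\label{thm:growth}
Let $G$ be a simple group of Lie type of rank at most $n$, or the
corresponding universal group of Lie type. If $X$ generates $G$ and
$\abs{X}\ge\abs{G}^{\varepsilon}$, then every element of $G$ is a product of
at most $k(n,\varepsilon)$ elements of $X\cup X^{-1}$.
\end{thm}

For simple $G$ one iterates the product theorem, which says that $X^3=G$ or
$\abs{X^3}\ge\abs{X}^{1+\eta}$, with $\eta=\eta(n)>0$. The universal case
follows because the order of the center is bounded in terms of $n$.

\section{A presentation of the field}\label{sec:field}

Let $F=\FF_q$, with $q>2$. For a homomorphism
$\phi:F^\times\to F^\times$, define
$$ S_\phi=\{a\in F-\{0,1\} \: : \: \phi(a)+\phi(1-a)=1\},\qquad
d(\phi)=\frac{\abs{S_\phi}}{q-2}. $$
The \emph{order} of $\phi$ is the size of its image. There are at most $m$
homomorphisms of order $m$.

\subsection{Multiplicative maps which are often additive}

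\begin{prop}\label{prop:rigid}
There is a constant $\delta>0$ such that the following holds for all large
$q$. If $d(\phi)\ge q^{-\delta}$, then either $\phi$ has order at most
$q^{1/8}$, or $\phi(x)=\sigma(x)\omega(x)$, where $\sigma$ is an automorphism
of $F$ and $\omega$ has order at most $q^{1/8}$.
\end{prop}

\begin{proof}
Put $K=q^{\delta}$, which we may assume is at least $2$. The constants implied
in $K^{O(1)}$ are absolute, and $\delta$ is taken small in terms of them. The
additive combinatorics that we use may be found in \cite{TaoVu}. Assume that
$\phi$ has order $m>q^{1/8}$.

We work in the ring $R=F\times F$, whose elements we write as $g=(g_1,g_2)$.
The graph $\Gamma=\{(x,\phi(x))\}$ is a subgroup of $R^\times$ of order $q-1$.
The number of pairs of elements of $\Gamma$ whose sum lies in $\Gamma$ is
$(q-1)\abs{S_\phi}\ge\abs{\Gamma}^2/2K$. The Balog--Szemer\'edi--Gowers
theorem gives a subset $A\subset\Gamma$ with
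$$ \abs{A}\ge K^{-O(1)}q,\qquad \abs{A-A}\le K^{O(1)}\abs{A}. $$
Put $H=A-A$. By the Pl\"unnecke--Ruzsa inequalities, $A+A$, $A+H$, and $A+H+H$
have size at most $K^{O(1)}\abs{A}$. By Ruzsa's covering lemma, $H+H$ is
covered by $K^{O(1)}$ translates of $H$.

For $g\in R$, let $\nu(g)$ be the least number of additive translates of $H$
that cover $gH$. Since $H=-H$, we have
\begin{equation}\label{eq:nu}
\nu(gh)\le\nu(g)\nu(h),\qquad \nu(g\pm h)\le K^{O(1)}\nu(g)\nu(h).
\end{equation}

We first produce many elements for which $\nu$ is small. Let
$$ B=\{g\in\Gamma \: : \: \abs{A\cap gA}\ge\abs{A}^2/2\abs{\Gamma}\}. $$
As $\sum_{g\in\Gamma}\abs{A\cap gA}=\abs{A}^2$, we have
$\abs{B}\ge\abs{A}/2$. Let $g\in B$, and put $A'=A\cap gA$. Then
$$ \abs{gA+A'}\le\abs{gA+gA}=\abs{A+A}\le K^{O(1)}\abs{A'}. $$
So $gA$ is covered by $K^{O(1)}$ translates of $A'-A'\subset H$. It follows
that $\nu(g)\le K^{O(1)}$.

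Next we show that $\nu$ is large on zero divisors. Let $A_2$ be the set of
second coordinates of elements of $A$. The fibers of $\phi$ have size
$(q-1)/m$, so $\abs{A_2}\ge K^{-O(1)}m$. Suppose that exactly one of $g_1$ and
$g_2$ is zero. Then
$$ \abs{A+gA}\ge\abs{A}\cdot\abs{A_2}. $$
Indeed, if $g_1=0$, then $A+gA$ has $\abs{A_2}$ elements above each of
$\abs{A}$ first coordinates. If $g_2=0$, it has at least $\abs{A}$ elements
above each of $\abs{A_2}$ second coordinates. On the other hand, $gA$ lies in
a translate of $gH$, so $\abs{A+gA}\le\nu(g)\abs{A+H}$. Hence
$\nu(g)\ge K^{-O(1)}q^{1/8}$.

Comparing these bounds by means of (\ref{eq:nu}), we obtain the following
statement for small $\delta$.
\begin{quote}
$(*)$ If $g$ is obtained from at most $18$ elements of $B$, counted with
repetition, by sums, differences, and products, then $g_1=0$ if and only if
$g_2=0$.
\end{quote}

We may also assume that $\abs{B}>\sqrt q$. For $x\in F$, the map
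$(b,c)\mapsto b_1-xc_1$ on $B\times B$ is then not injective. Elements of $B$
are determined by their first coordinates, so $x=u_1/v_1$ for some
$u,v\in B-B$ with $v_1\ne0$. By $(*)$ we have $v_2\ne0$, and we define
$$ \sigma(x)=u_2/v_2. $$
If $(u',v')$ also represents $x$, then $(*)$ applied to $uv'-u'v$ shows that
it gives the same value. Now let $(u,v)$, $(u',v')$, and $(u'',v'')$ represent
$x$, $x'$, and $x''$. If $x''=x+x'$, apply $(*)$ to
$uv'v''+u'vv''-u''vv'$. If $x''=xx'$, apply it to $uu'v''-u''vv'$. We conclude
that $\sigma$ is additive and multiplicative. As $\sigma(1)=1$, it is an
automorphism of $F$.

Finally, let $b\in B$, and let $(u,v)$ represent $b_1$. Applying $(*)$ to
$u-bv$ gives $\sigma(b_1)=b_2=\phi(b_1)$. So the kernel of
$\omega=\phi/\sigma$ has at least $\abs{B}$ elements, and $\omega$ has order
at most $K^{O(1)}\le q^{1/8}$.
\end{proof}

\subsection{The exceptional maps}

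\begin{lem}\label{lem:exceptional}
Let $q$ be large, and let $\omega$ have order $m$, where $2\le m\le q^{1/8}$.
If $\phi(x)=\omega(x)$, or if $\phi(x)=x\,\omega(x)$, then
$d(\phi)\le 3/(2m)$.
\end{lem}

\begin{proof}
For $u$ and $v$ in the image of $\omega$, let $N(u,v)$ be the number of
$a\ne0,1$ with $\omega(a)=u$ and $\omega(1-a)=v$. Expand these conditions in
the complex characters of $F^\times/\ker\omega$. The pair of trivial
characters contributes $q-2$, and every other Jacobi sum has absolute value at
most $\sqrt q$. Thus
$$ N(u,v)\le (q-2)/m^2+\sqrt q. $$
If $\phi=\omega$, only the pairs with $u+v=1$ contribute to $S_\phi$, so
$\abs{S_\phi}\le(q-2)/m+m\sqrt q$.

If $\phi(x)=x\,\omega(x)$, the condition on $a$ becomes $(u-v)a=1-v$. This has
at most one solution unless $u=v=1$. So
$\abs{S_\phi}\le(q-1)/m+m^2$. In both cases the lemma follows from
$m\le q^{1/8}$.
\end{proof}

\subsection{The choice of trinomials}

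\begin{thm}\label{thm:field}
There is a constant $r$ such that, for every finite field $F$ of
characteristic $p$, the kernel of $\FF_p[F^\times]\to F$ is generated as an
ideal by at most $r$ elements $[a]+[1-a]-[1]$ with $a\in F-\{0,1\}$.
\end{thm}

\begin{proof}
If $q=2$ the kernel is zero, so let $q>2$. The algebra $\FF_p[F^\times]$ is a
product of fields. Its homomorphisms to $\overline{\FF}_p$ are the linear
extensions of the homomorphisms $\phi:F^\times\to F^\times$. It therefore
suffices to find $a_1,\dots,a_r$ such that any $\phi$ with
$a_1,\dots,a_r\in S_\phi$ is an automorphism of $F$.

If $q$ is bounded we use all $a\ne0,1$. They force
$\phi(x+y)=\phi(x)+\phi(y)$ whenever $x$, $y$, and $x+y$ are nonzero.
Applying this also to $(x+y)+(-y)$ gives $\phi(-y)=-\phi(y)$, so $\phi$ is
additive.

If $q$ is large, choose the $a_i$ independently and uniformly from
$F-\{0,1\}$. They all lie in $S_\phi$ with probability $d(\phi)^r$. The set
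$S_\phi$ is empty for the trivial homomorphism, and it is unchanged when
$\phi$ is composed with an automorphism of $F$. So by
Proposition~\ref{prop:rigid}, it suffices to avoid the sets $S_\phi$ with
$d(\phi)<q^{-\delta}$ and those considered in Lemma~\ref{lem:exceptional}. The
probability of failure is at most
$$ q^{1-r\delta}+2\sum_{m\ge2}m\left(\frac{3}{2m}\right)^r. $$
This is less than $1$ if $r$ is a large enough constant.
\end{proof}

\section{Groups of bounded rank}\label{sec:bounded}

In this section $G$ is a universal group of Lie type of bounded rank, not of
type ${}^2G_2$. We may assume that $q$ is large, since otherwise $G$ has
bounded order. Let $(B,N)$ be the usual Tits system, with $T=B\cap N$. For
each root $\alpha$ of the Weyl group $N/T$, let $U_\alpha$ be the full root
group, and put $K_\alpha=\langle U_\alpha,U_{-\alpha}\rangle$. We refer to
\cite[Ch.~2]{GLS} for the structure of these groups. Each $K_\alpha$ is of
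type $SL_2$, $SU_3$, or $Sz$.

\subsection{Root groups}

Let $F$ be a finite field of characteristic $p$ with $\abs{F}>4$. We consider
a finite group $U$ with an action of $F^\times$, together with the following
data:
\begin{itemize}
\item an invariant central subgroup $Z$, and an isomorphism $U/Z\cong F$ under
which $F^\times$ acts by multiplication;
\item a biadditive map $\beta:F\times F\to Z$ such that
$\beta(b,c)^t=\beta(tb,tc)$ and $\beta(F,1)=Z$.
\end{itemize}
The root groups are of this form. For $SL_2$ we have $Z=1$. For $SU_3(q)$ we
have $F=\FF_{q^2}$ and $Z\cong\FF_q$, on which $t$ acts by $t^{1+q}$, and we
take $\beta(b,c)=bc^q+b^qc$. For $Sz(q)$ we have $Z\cong F=\FF_q$, on which
$t$ acts by $t^{1+\theta}$, where $\theta$ is the automorphism with
$t^{\theta^2}=t^2$. Here we take $\beta(b,c)=bc^\theta$.

\begin{lem}\label{lem:propagate}
If $Z\rtimes F^\times$ is tight, then so is $U\rtimes F^\times$.
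\end{lem}

\begin{proof}
By a \emph{monomial} we shall mean a product of powers of the four forms
$$ f_1=X,\quad f_2=Y,\quad f_3=X+Y,\quad f_4=X^2+XY+Y^2. $$
Its degree is its degree in $X$ and $Y$. Consider the five monomials
$$ f_2f_3f_4,\quad f_1f_3f_4,\quad f_1f_2f_4,\quad f_1^2f_2f_3,\quad
f_1f_2^2f_3, $$
which we denote $e_1,\dots,e_5$. They span the integral forms of degree $4$.
Indeed, the first three span the multiples of $f_4$. The quotient by these
multiples is $\ZZ[\zeta_3]$, via $(X,Y)\mapsto(\zeta_3,1)$, and the last two
map to $-\zeta_3$ and $-1$. So every monomial $g$ of degree $4$ may be written
$$ g=\textstyle\sum_k n_k(g)\,e_k,\qquad n_k(g)\in\ZZ. $$
Each $e_k$ is divisible by three of the $f_i$. Hence any three of the $e_k$
have a common factor $f_i$.

Choose a generator $\xi$ of $F^\times$. Since $\abs{F}>4$, no $f_i$ vanishes
at $(\xi,1)$. We use the same letter for a monomial and for its value at this
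point. Let $x\in U$ lift $1\in F$, and write $x(t)=x^t$ for $t\in F^\times$.
Let $a_1,\dots,a_r$ be given by Theorem~\ref{thm:field}.

Define $\Gamma$ to be the quotient of $(Z\rtimes F^\times)*\langle x\rangle$,
with $\langle x\rangle$ infinite cyclic, by the relations below. A statement
that an element lies in a coset of $Z$ stands for the corresponding equation
which holds in $U$.
\begin{enumerate}
\item $x(g)\in\prod_kx(e_k)^{n_k(g)}Z$, for all monomials $g$ of degree $4$.
\item $[x(g),\beta(g',g'')]=1$ and $[x(g),x(g')]\in Z$, for all monomials
$g,g',g''$ of equal degree at most $3$.
\item $x^p\in Z$, and $x(a_i)x(1-a_i)\in xZ$ for $1\le i\le r$.
\end{enumerate}
This presentation has bounded weight, and $\Gamma$ maps onto
$U\rtimes F^\times$.

We claim that $x(g)$ commutes with $\beta(g',g'')$ in $\Gamma$ whenever the
monomials $g,g',g''$ have the same degree $d$. For $d\le3$ this is (2). Let
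$d\ge4$. Then $g$ has a monomial factor of degree exactly $4$; let $h$ be the
complementary factor. Conjugating (1) by $h$ shows that $x(g)$ lies in the
subgroup generated by $Z$ and the elements $x(he_k)$. Define $h'$ and $h''$
similarly. By biadditivity, $\beta(g',g'')$ lies in the subgroup generated by
the elements $\beta(h'e_{k'},h''e_{k''})$. Since $Z$ is abelian, it suffices
to prove the claim for the triples
$$ (he_k,\ h'e_{k'},\ h''e_{k''}). $$
Such a triple has a common factor $f_i$. Dividing by $f_i$ lowers the degree,
and conjugation by $f_i\in F^\times$ carries the relation for the smaller
triple to the one we want. The claim follows by induction.

Taking $g=g''=Y^d$ and $g'=X^d$, we find that $x$ commutes with
$\beta(\xi^d,1)$ for all $d$. So $x$ centralizes $Z$, and $Z$ is normal in
$\Gamma$. In $\Gamma/Z$, the same induction with two monomials shows that
$x(g)$ and $x(g')$ commute whenever $g$ and $g'$ have the same degree. In
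particular $x$ commutes with every $x(\xi^d)$.

The normal closure of $x$ in $\Gamma/Z$ is therefore abelian. By (3) it is a
cyclic $\FF_p[F^\times]$-module annihilated by the trinomials of
Theorem~\ref{thm:field}, so it has at most $\abs{F}$ elements. Hence
$\Gamma\cong U\rtimes F^\times$. Every element of this group lies in
$Z\rtimes F^\times$ or in some $x(t)(Z\rtimes F^\times)$, and so is short.
\end{proof}

\begin{cor}\label{cor:root}
Each group $U_\alpha T$ is tight.
\end{cor}

\begin{proof}
Lemma~\ref{lem:propagate} with $Z=1$ shows that $F\rtimes F^\times$ is tight.
In the unitary and Suzuki cases, $Z\rtimes F^\times$ is a central extension of
$\FF_q\rtimes\FF_q^\times$ by a cyclic group. It is tight by
Lemma~\ref{lem:closure}, and so $U_\alpha\rtimes F^\times$ is tight in all
cases. The torus $T$ acts on $U_\alpha$ through a subgroup of $F^\times$ of
index at most $3$. The kernel is a central subgroup of $U_\alpha T$ with a
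bounded number of generators. Now apply Lemma~\ref{lem:closure} twice more.
\end{proof}

\subsection{The Borel subgroup}

\begin{lem}\label{lem:pairs}
Let $\alpha$ and $\beta$ be distinct positive roots. Then $U_\alpha$ is
generated by the conjugates of boundedly many elements under $C_T(U_\beta)$.
\end{lem}

\begin{proof}
Suppose first that $G$ is not of type ${}^2F_4$. There is a cocharacter
$\lambda$ of the maximal split torus with $\langle\beta,\lambda\rangle=0$ and
with $k=\langle\alpha,\lambda\rangle$ nonzero and bounded. The group
$\lambda(\FF_q^\times)$ centralizes $U_\beta$. The group $U_\alpha$ has a
filtration with at most two quotients. They are $\FF_q$-vector spaces of
dimension at most $3$, on which $\lambda(t)$ acts by $t^k$ and $t^{2k}$. A
subgroup of index $m$ in $\FF_q^\times$ spans a subfield over which $\FF_q$
has degree at most $m$. So each quotient is generated by boundedly many
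elements as a module over $\lambda(\FF_q^\times)$.

For ${}^2F_4(q)$, the special isogeny makes the root lattice $\Lambda$ of
$F_4$ a free module of rank two over $\mathcal{O}=\ZZ[\sqrt2]$. Letting
$\sqrt2$ act on $\FF_q^\times$ by $\theta$, we have
$T=\Hom_{\mathcal{O}}(\Lambda,\FF_q^\times)$. The roots of $F_4$ that
contribute to a given $U_\alpha$ span an $\mathcal{O}$-module of rank one, and
distinct positive $\alpha$ give independent modules. We may therefore argue as
before, with $\lambda\in\Hom_{\mathcal{O}}(\Lambda,\mathcal{O})$. For nonzero
$k\in\mathcal{O}$, the image of $t\mapsto t^k$ has index at most the absolute
value of the norm of $k$.
\end{proof}

\begin{prop}\label{prop:borel}
The group $B$ is tight.
\end{prop}

\begin{proof}
List the positive root groups $U_1,\dots,U_s$ in the order given by a reduced
word for the longest element of the Weyl group. Then $B=U_1\cdots U_sT$, with
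unique factorization, and
$$ [U_i,U_j]\subset U_{i+1}\cdots U_{j-1}\qquad(i<j). $$
For each $i<j$, Lemma~\ref{lem:pairs} gives bounded sets $X_0\subset U_i$ and
$Y_0\subset U_j$ with the following property. The set $X$ of
$C_T(U_j)$-conjugates of $X_0$ generates $U_i$, and the set $Y$ of
$C_T(U_i)$-conjugates of $Y_0$ generates $U_j$. Every pair in $X\times Y$ is
then conjugate under $T$ to a pair in $X_0\times Y_0$.

Let $\Gamma$ be the amalgamated product of the groups $U_iT$ over $T$, modulo
the relations that express $[x,y]$ as an element of $U_{i+1}\cdots U_{j-1}$,
for all $i<j$ and $(x,y)\in X_0\times Y_0$. By Corollary~\ref{cor:root}, it
has a presentation of bounded weight.

We show by induction on $j-i$ that $U_i\cdots U_j$ is a subgroup of $\Gamma$.
By unique factorization in $B$, it then maps injectively to $B$. Put
$V=U_{i+1}\cdots U_{j-1}$. The group $U_iV$ embeds in $B$, so $U_i$ normalizes
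$V$. Conjugating the relations by $T$ gives $[x,y]\in V$ for all $x\in X$ and
$y\in Y$. So each $x\in X$ normalizes the finite group
$VU_j=\langle V,Y\rangle$. Hence $U_iVU_j$ is a subgroup.

It follows that $\Gamma=U_1\cdots U_sT\cong B$, and that every element is
short.
\end{proof}

\subsection{The building}

In rank one we need the following result. For $SL_2$ it is immediate from the
Bruhat decomposition, because the torus has at most two orbits on the
nontrivial elements of $U$. For $Sz$ it is due to Suzuki \cite{Suzuki}, and
for $SU_3$ to Hulpke and Seress \cite{HS}; see also \cite[\S4]{GKKL1}. Whether
one works with $SU_3$ or $PSU_3$ is immaterial, since the center lies in the
torus.

\begin{thm}[Suzuki, Hulpke--Seress]\label{thm:rankone}
Let $K$ be $SL_2(q)$, $SU_3(q)$, or $Sz(q)$. Let $UT_K$ be a Borel subgroup,
and let $w$ represent the nontrivial element of the Weyl group. Then $K$ is
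the quotient of $UT_K*_{T_K}\langle T_K,w\rangle$ by a bounded number of
relations
$$ wuw=u'twu''\qquad(u,u',u''\in U,\ t\in T_K). $$
\end{thm}

In higher rank we use a theorem of Tits \cite[II.1.7]{Serre}: a group with a
Tits system is the sum of $N$ and the minimal parabolic subgroups
$P_\alpha\supsetneq B$, amalgamated along their intersections.

\begin{prop}\label{prop:tight}
The groups $G$ and $G/Z(G)$ are tight.
\end{prop}

\begin{proof}
The group $N$ is tight by Lemma~\ref{lem:closure}. For each simple root
$\alpha$, choose $w_\alpha\in N\cap K_\alpha$ representing the corresponding
reflection. Let $\Gamma$ be the quotient of $B*_TN$ by the following
relations, for each $\alpha$:
\begin{enumerate}
\item the relations of Theorem~\ref{thm:rankone} for $K_\alpha$;
\item for each positive $\beta\ne\alpha$, the relations giving
$x^{w_\alpha}$ as an element of $B$, where $x$ runs over a bounded set whose
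$T$-conjugates generate $U_\beta$.
\end{enumerate}
Then $\Gamma$ has a presentation of bounded weight and maps onto $G$.

By (1), the subgroup of $\Gamma$ generated by $U_\alpha$, $T\cap K_\alpha$,
and $w_\alpha$ is a copy of $K_\alpha$. It is normalized by $T$. By (2), the
group $TK_\alpha$ normalizes $R_\alpha=\prod_{\beta\ne\alpha}U_\beta$, the
product being over positive roots. So $R_\alpha TK_\alpha$ is a subgroup of
$\Gamma$, of order at most $\abs{P_\alpha}$, and it maps isomorphically to
$P_\alpha$. The theorem of Tits now gives an inverse to $\Gamma\to G$. Every
element is short because $G=BNB$. The statement for $G/Z(G)$ follows from
Lemma~\ref{lem:closure}.
\end{proof}

\begin{cor}\label{cor:bounded}
Theorem~\ref{thm:main} holds for groups of bounded rank.
\end{cor}

\begin{proof}
Put $S=G/Z(G)$. The image of $T$ contains an element $a$ of order at least
$\abs{S}^\varepsilon$, where $\varepsilon>0$ depends only on the rank. Choose
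$b$ with $S=\langle a,b\rangle$. Theorem~\ref{thm:growth}, applied to
$\langle a\rangle\cup\{b\}$, shows that every element of $S$ is short in $a$
and $b$. Now apply Proposition~\ref{prop:tight}, Lemma~\ref{lem:change}, and
Remark~\ref{rmk:exponents}.
\end{proof}

\section{Classical groups of large rank}\label{sec:large}

Now let $G$ be a universal classical group of large rank $n$. Number the nodes
of its twisted Dynkin diagram so that $1,\dots,l$, with $l=n-2$, form a
diagram of type $A_l$, and so that the nodes $n-1$ and $n$ are joined to no
node $i<l$. For a set $I$ of nodes, let $K_I$ be the subgroup generated by the
rank one groups $K_i$ with $i\in I$. We have
$$ K_{\{1,\dots,l\}}=SL_{l+1}(F), $$
where $F$ is $\FF_{q^2}$ in the unitary case and $\FF_q$ otherwise. Put
$J=\{n-5,\dots,n\}$. The group $K_J$ is quasisimple, and it is tight by
Proposition~\ref{prop:tight}.

We let $SL_{l+1}(F)$ act on row vectors, with basis $v_1,\dots,v_{l+1}$.
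Define $w_i\in K_i$ by $v_i\mapsto v_{i+1}$ and $v_{i+1}\mapsto-v_i$, and put
$$ c=w_lw_{l-1}\cdots w_1. $$
Then $c$ sends $v_i$ to $v_{i+1}$ for $i\le l$. So conjugation by $c^j$ shifts
a diagonal block by $j$ places, provided that the shifted block still fits in
the matrix.

\subsection{Special linear groups of special degree}

Let $\ell>3$ be a prime, and put $m=\ell+2$. We use the presentation of the
alternating group $A_m$ in \cite[\S3.1]{GKKL2}. It has bounded weight, and its
exponents are $O(\ell)$. Its three generators are the cycle
$\rho=(1,\dots,\ell)$, a $3$-cycle $\tau=(i,\ell+1,\ell+2)$, and a further
element $\eta$. It is shown there that even permutations of bounded support,
and cycles $(i,i+1,\dots,j)$ of odd length, are short in these generators,
again with exponents $O(\ell)$. We regard $A_m$ as a group of permutation
matrices.

\begin{prop}\label{prop:SLm}
The group $SL_m(F)$ has a presentation of bounded weight on $\rho$, $\tau$,
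$\eta$, and a tight generating set of the block $SL_4(F)$ on the first four
coordinates. In these generators, the elements of each $K_i$ and all products
$w_jw_{j-1}\cdots w_i$ are short.
\end{prop}

\begin{proof}
Let $\Gamma$ be the quotient of $A_m*SL_4(F)$ in which the two copies of $A_4$
are identified, and in which $K_1$ commutes with $\Alt\{3,\dots,m\}$. Each of
these subgroups is generated by boundedly many short elements, so the weight
is bounded.

Write $x_{12}(t)\in K_1$ for the elementary matrix. For $i\ne j$, define
$x_{ij}(t)=x_{12}(t)^\pi$, where $\pi\in A_m$ sends $(1,2)$ to $(i,j)$. This
is independent of $\pi$. Since $A_4$ is $2$-transitive, it agrees with the
elementary matrix in $SL_4(F)$ when $i,j\le4$. A Steinberg relation involves
at most four indices, and $A_m$ is $4$-transitive. So every Steinberg relation
is conjugate to one that holds in $SL_4(F)$. Over a finite field these
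relations present $SL_m(F)$ \cite[\S6]{Steinberg}. The $x_{ij}(t)$ therefore
generate a copy of $SL_m(F)$. This copy is normal in $\Gamma$ and contains
$SL_4(F)$. It thus contains the normal closure $A_m$ of $A_4$, and so is all
of $\Gamma$.

Each $K_i$ is conjugate to $K_1$ by an even permutation of bounded support. We
have $w_i^\rho=w_{i+1}$ for $i\le\ell-2$. The last assertion follows from
this and (\ref{eq:horner}).
\end{proof}

\subsection{Gluing}

We use the Curtis--Tits theorem in the form of \cite[Theorem~2.9.3]{GLS}: a
universal group of Lie type of rank at least $3$ is the universal completion
of the amalgam of its subgroups $K_I$ with $\abs{I}\le2$. Suppose that $I$ and
$I'$ are connected sets of nodes which meet, and that no node of $I-I'$ is
joined to a node of $I'-I$. It follows that $K_{I\cup I'}$ is obtained from
$K_I*K_{I'}$ by identifying the two copies of $K_{I\cap I'}$ and making
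$K_{I-I'}$ commute with $K_{I'-I}$.

\begin{prop}\label{prop:glue}
Let $m=\ell+2$ be as above, with $m\le l$ and $l/m$ bounded. Then $G$ has a
presentation of bounded weight whose generators are a tight generating set of
$K_J$, together with boundedly many shifts, by powers of $c$, of the
generators in Proposition~\ref{prop:SLm}. The element $c$, the elements of
each $K_i$, and the elements of $Z(G)$ are short in these generators.
\end{prop}

\begin{proof}
Cover $\{1,\dots,l\}$ by boundedly many intervals of $m-1$ nodes, each meeting
the next. Present the corresponding copies of $SL_m(F)$ by
Proposition~\ref{prop:SLm}. If $I=\{i,\dots,j\}$ lies in one of these
intervals, then $K_I$ is generated by $K_i$ and $w_j\cdots w_i$. So it is
generated by boundedly many short elements. An arbitrary subinterval of
$\{1,\dots,l\}$ is a union of boundedly many such $I$, so the same holds for
it. We may therefore glue the copies of $SL_m(F)$ one after another, and then
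glue on $K_J$, adding relations of bounded weight at each step. All products
$w_j\cdots w_i$ are short, and in particular $c$ is short.

Let $z\in Z(G)$. The torus of $G$ is the product of the tori of the $K_i$, so
$z=z_1z_2$, with $z_1\in SL_{l+1}(F)$ diagonal and $z_2\in K_{\{n-1,n\}}$. The
element $z_2$ is short. Both $z$ and $z_2$ centralize $K_1,\dots,K_{l-1}$, so
$$ z_1=\diag(\lambda,\dots,\lambda,\lambda^{-l}) $$
for some $\lambda\in F^\times$. This is the product of the conjugates of
$\diag(1,\dots,1,\lambda,\lambda^{-1})\in K_l$ by the first $l$ powers of
$w_{l-1}\cdots w_1$. It is short by (\ref{eq:horner}).
\end{proof}

\subsection{Two generators}\label{sec:two}

One of our generators will be $c$. The other will be a product of elements
with disjoint supports, which we shall separate by taking commutators.

Put $M=\abs{K_J}$, so that $M\le\abs{F}^{O(1)}$. The group $SL_k(F)$ has an
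element $u_0$ of order $(\abs{F}^k-1)/(\abs{F}-1)$, and its center has order
at most $k$. Fix an absolute constant $k\ge4$ so large that $y=u_0^M$ is not
central.

The commutators $[y,u]$, for $u\in SL_k(F)$, generate a noncentral normal
subgroup, and hence generate $SL_k(F)$. Their number is the index of the
proper subgroup $C(y)$, which is at least $\abs{F}$. Apply
Theorem~\ref{thm:growth} to the members of a tight generating set of
$SL_k(F)$. We obtain elements $u_1,\dots,u_s$, where $s$ is an absolute
constant, such that
\begin{equation}\label{eq:allshort}
\text{every element of $SL_k(F)$ is short in $[y,u_1],\dots,[y,u_s]$.}
\end{equation}
By the theorem of Guralnick and Kantor, we may also choose $x_0\in K_J$ with
$\langle K_l,x_0\rangle=K_J$.

By Bertrand's postulate there is a prime $\ell$ with
$l/2^{s+5}\le\ell\le l/2^{s+4}$. Put $m=\ell+2$ and $u_{s+1}=\eta$. Since $l$
is large, we have $m\ge k$ and $2^{s+2}m\le l-4$. Regard
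$u_0,\dots,u_{s+1}$ as blocks in the first $m$ coordinates. For such a block
$u$, and for $0\le j<2^{s+2}$, write $u\{j\}=u^{c^{jm}}$. Blocks with
different values of $j$ commute with each other, and all of them commute with
$K_J$. Define
$$ a=x_0\prod_{i=0}^{s+1}u_i\{2^i\}. $$

\begin{prop}\label{prop:two}
The generators in Proposition~\ref{prop:glue} are short in $a$ and $c$.
\end{prop}

\begin{proof}
Since $x_0^M=1$, we have $a^M=\prod_iu_i^M\{2^i\}$. Fix $j$ with
$1\le j\le s$. The conjugate of $a^M$ by $c^{(2^j-1)m}$ has its blocks in the
positions $2^i+2^j-1$. The equation $2^i+2^j-1=2^{i'}$ forces $i=0$ and
$i'=j$. Therefore
$$ \bigl[(a^M)^{c^{(2^j-1)m}},\,a\bigr]=[y,u_j]\{2^j\}. $$
So each $[y,u_j]$ is short in $a$ and $c$. By (\ref{eq:allshort}), so is every
element of the first block $SL_k(F)$, and hence every element of any of its
shifts.

This accounts for the generators of $SL_4(F)$, and for the elements of
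$K_1,\dots,K_l$. Since $\ell$ is odd, $\rho=w_{\ell-1}\cdots w_1$, which is
short by (\ref{eq:horner}). The element $\tau$ is conjugate by a power of
$\rho$ to a $3$-cycle on consecutive coordinates, so it is short too.

We may now remove $u_0,\dots,u_s$ from $a$. It follows that
$$ a'=x_0\,\eta\{2^{s+1}\} $$
is short. As $\eta\{2^{s+1}\}$ commutes with $K_J$, we have
$K_l^{(a')^i}=K_l^{x_0^i}$. So every element of
$$ X=\bigcup_{0\le i<M}K_l^{x_0^i} $$
is short. The subgroup generated by $X$ is normalized by $K_l$ and $x_0$. It
is thus a noncentral normal subgroup of $K_J$, and equals $K_J$. Since
$\abs{X}\ge\abs{F}$, Theorem~\ref{thm:growth} shows that every element of
$K_J$ is short. In particular $x_0$ is short, and then so is $\eta$. The
remaining generators are conjugates of these by powers of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Corollary~\ref{cor:bounded}, we may assume that the group is $G/Z(G)$, with
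$G$ classical of large rank. Every element of $SL_k(F)$ is a product of
boundedly many elements of $K_1,\dots,K_{k-1}$. So $a$, like $c$, is short in
the generators of Proposition~\ref{prop:glue}. By Proposition~\ref{prop:two}
and Lemma~\ref{lem:change}, the group $G$ has a presentation of bounded weight
on $a$ and $c$. The center of $G$ is generated by at most two elements, and
they are short. Adding them as relators gives a presentation of $G/Z(G)$.

It remains to bound the exponents. Those that come from the tight groups
$SL_4(F)$, $SL_k(F)$, and $K_J$ are at most $q^{O(1)}$, by
Remark~\ref{rmk:exponents}. Those that come from $A_m$, from
(\ref{eq:horner}), and from powers of $c$ and $\rho$ are $O(n)$. The powers of
$a$ and $a'$ have exponents at most $M\le q^{O(1)}$.
\end{proof}

\end{document}
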